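\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
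\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[The Bertini--Sard theorem for Lagrangian fibrations]
{The Bertini--Sard theorem for Lagrangian fibrations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G17, 14D06, 14J42, 14H05, 11G10}

\begin{abstract}
Quasi-elliptic fibrations exist only in characteristics two and three. We prove that the same bound holds for Lagrangian fibrations of every dimension: if a Lagrangian fibration has a separable reduction in characteristic $p\geq5$ whose total space is smooth and symplectic, then the general fibre of the reduction is smooth. This follows from a form of Ng\^o's $\delta$-inequality that is valid in every characteristic, and whose error term comes from Minkowski's bound for finite linear groups. We also give a sharp bound for the degree of a constant field extension that removes the singular primes of a function field, and deduce a Severi inequality on arbitrary smooth surfaces.
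\end{abstract}

\maketitle

\section{Introduction}

In positive characteristic, a morphism between smooth varieties can have all of its fibres singular, contrary to the Bertini--Sard theorem. For fibrations by integral curves of arithmetic genus $g$, Tate \cite{Tate52} showed that such moving singularities require $p\leq 2g+1$. For $g=1$ one is left with the quasi-elliptic fibrations of Bombieri and Mumford \cite{BM76}, in characteristics two and three. For $g=3$ there are explicit classifications. In particular, Hilario and St\"ohr \cite{HiSt25} describe a class of fibrations by quartics in characteristic two, and remove the moving singularity by a purely inseparable extension of the base.

One would like to know which fibrations of higher relative dimension obey the bound $p\leq3$ of the genus one case. Triviality of the canonical class of the fibres is not enough. Wang and Zhang \cite{WZ26} found regular, geometrically integral but geometrically non-normal surfaces with numerically trivial canonical class for $p=5$ and $p=7$. For every $p\geq5$, the Calabi--Yau hypersurfaces $\sum t_ix_i^p=x_1\cdots x_p$ in $\PP^{p-1}$ form a family with smooth total space, which lifts to characteristic zero, and every member is singular along $x_1=x_2=0$. For degenerations of abelian varieties of dimension $n$, the classical estimate of Serre and Tate \cite{ST68} excludes wild monodromy only when $p>2n+1$.

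In this paper we show that for Lagrangian fibrations the bound $p\leq3$ persists in all dimensions. Let $S$ be the spectrum of a field or of a discrete valuation ring. By a \emph{Lagrangian fibration} over $S$ we mean a projective morphism $f:M\to B$ of integral, separated, smooth $S$-schemes of finite type, of relative dimensions $2n$ and $n$, together with a nowhere degenerate form $\omega\in H^0(M,\Omega^2_{M/S})$, such that the geometric generic fibre of $f$ is an abelian variety on which $\omega$ vanishes. The base $B$ need not be proper.

\begin{thm}\label{main}
Let $f:M\to B$ be a Lagrangian fibration over a discrete valuation ring with residue field $k$ of characteristic $p$. Assume that the reduction $f_k:M_k\to B_k$ is separable, i.e., that its fibres over the generic points of $B_k$ are geometrically reduced.
\begin{enumerate}[\upshape (a)]
\item If $p\geq5$, then the general fibre of $f_k$ is smooth, and is geometrically an abelian variety.
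\item For $p=2$ and $p=3$ this fails in every dimension $n\geq1$.
\end{enumerate}
\end{thm}

\noindent
The theorem applies to reductions of hyperk\"ahler varieties, including the supersingular ones (see Corollary~\ref{hk}).

It is a special case of an inequality that concerns all points of the base. Let $b\in B$ lie over $s\in S$, and let $c(b)$ be the codimension of its closure in $B_s$. If the fibre $M_b$ is geometrically integral of dimension $n$, then its smooth locus is geometrically a commutative algebraic group (see Section~\ref{group}). We write $\de(b)$ for the dimension of the affine part of this group. In characteristic zero one has $\de(b)\leq c(b)$. This is the $\de$-regularity on which Ng\^o's support theorem rests; see \cite{Ngo11}, \cite{AF16}, and for more general fibres \cite{Kim24}, \cite{CKS26}. The proofs use generic smoothness. In positive characteristic Ng\^o obtained the inequality for Hitchin fibrations whose twisting divisor has large degree compared with $\de$ \cite[5.7]{Ngo10}. To treat arbitrary Lagrangian fibrations we use Minkowski's exponent
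\[
\mu_p(m):=\Big\lfloor\frac{m}{p-1}\Big\rfloor+\Big\lfloor\frac{m}{p(p-1)}\Big\rfloor+\Big\lfloor\frac{m}{p^2(p-1)}\Big\rfloor+\cdots .
\]

\begin{thm}\label{delta}
Let $f:M\to B$ be a Lagrangian fibration over $S$. Let $b\in B$ be a point of residue characteristic $p>0$ whose fibre is geometrically integral of dimension $n$.
\begin{enumerate}[\upshape (a)]
\item We have
\[ \de(b)\leq c(b)+\mu_p\big(2\de(b)\big). \]
In particular, $\de(b)\leq c(b)$ whenever $p>2n+1$.
\item If $5\leq p\leq 2n+1$, then there are $f$ and $b$ as above, over $\ov\F_p$, with $\de(b)>c(b)$.
\end{enumerate}
\end{thm}

The proof compares two estimates for the inseparability of a fixed point of the affine part. In Section~\ref{group} we show that the symplectic form forces the field of definition of such a point to have inseparable degree at least $p^{\de-c}$. In Section~\ref{monodromy} we use semistable reduction to construct a point that is fixed to first order, and whose field of definition has inseparable degree at most $p^{\mu_p(2\de)}$.

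For fibrations by curves, the amount of inseparability needed to remove the moving singularities can be bounded sharply, and independently of the dimension of the base. This is done in Section~\ref{curves}.

\begin{thm}\label{ff}
Let $p>0$ be the characteristic.
\begin{enumerate}[\upshape (a)]
\item Let $F|K$ be a one-dimensional separable function field of genus $g$ and geometric genus $\ov g$. Then there is a purely inseparable extension $K'|K$ with
\[ [K':K]\leq p^{\,2(g-\ov g)/(p-1)} \]
such that $FK'|K'$ has genus $\ov g$. For odd $p$ the bound is attained with $g-\ov g$ arbitrarily large.
\item Let $Y$ be a smooth projective surface over an algebraically closed field, and let $V$ be an irreducible subvariety of its Hilbert scheme whose geometric generic member $C$ is an integral curve. Let $\nu:\wt C\to Y$ be given by the normalization of $C$, and let $\de=p_a(C)-p_a(\wt C)$. Then
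\[ \dim V\leq h^0\big(\wt C,\omega_{\wt C}\otimes\nu^*\omega_Y^{-1}\big)+\frac{2\de}{p-1}. \]
\end{enumerate}
\end{thm}

\noindent
Without the last term, (b) is the classical bound in characteristic zero. In positive characteristic the expected dimension bound was proved for toric surfaces by Tyomkin \cite{Tyo13}, and the rigidity of rational curves with mild singularities by Ito, Ito and Liedtke \cite{IIL20}. An error term is needed even on K3 surfaces, since by a theorem of Zou \cite{Zou26} the supersingular ones of Artin invariant at most nine are unirational.

Section~\ref{examples} contains the examples that prove parts (b) of Theorems~\ref{main} and~\ref{delta}, and shows that separability cannot be dropped from Theorem~\ref{main}. Two questions remain open. Our method says nothing about symplectic fibrations in characteristic $p$ that neither lift nor deform to generically smooth ones. Moreover, our examples attain equality in Theorem~\ref{delta}~(a) only for $\de<p(p-1)/2$, and we do not know whether the later terms of $\mu_p$ are needed.

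\section{The group law on a Lagrangian fibration}\label{group}

Let $f:M\to B$ be a Lagrangian fibration over $S$. The schemes $M$ and $B$ are regular and $f_*\OO_M=\OO_B$, so the fibres of $f$ are geometrically connected. We call an open subscheme $P\subset M$ a \emph{group of translations} if it is a smooth commutative $B$-group scheme with connected fibres whose action on itself extends to an action on $M$ over $B$. The generic fibre of $P$ is then a smooth connected group that geometrically contains no rational curve. Hence it is an abelian variety $A$, and it is the whole generic fibre of $f$.

In characteristic zero the next proposition is found in \cite{AF16}; see also \cite{Kim24} and \cite{Kol25}. We give a proof that works in any characteristic.

\begin{prop}\label{law}
Assume that $f$ is flat with geometrically integral fibres, and that its smooth locus $P$ admits a section $e$. Then $P$ is a group of translations with neutral element $e$.
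\end{prop}

\begin{proof}
The assertion is local on $B$, so we take $B$ affine. Let $N:=P\times_BM$, with projection $q:N\to P$. The scheme $N$ is integral and smooth over $S$, and $q_*\OO_N=\OO_P$. Addition on the generic fibre defines a birational map over $P$
\[ \tau:N\dashrightarrow N,\qquad (x,y)\mapsto(x,x+y). \]
As $N$ is regular and $q$ is proper, the domains of definition $W$ and $W'$ of $\tau$ and $\tau^{-1}$ have complements of codimension at least two.

The Pfaffian of $\omega$ trivializes $\det\Omega_{M/S}$, and so $\det\Omega_{N/S}\cong q^*\det\Omega_{P/B}$. Hence the Jacobian determinant of $\tau$ is a regular function on $W$. It extends to $N$, and therefore comes from $P$. The same holds for $\tau^{-1}$, and the product of the two functions is $1$. Thus $\tau|_W$ and $\tau^{-1}|_{W'}$ are \'etale. By Zariski's main theorem they are open immersions, and so $\tau$ restricts to an isomorphism $W\cong W'$.

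Let $L$ be a $q$-ample line bundle, and let $L'$ be the line bundle on the regular scheme $N$ that extends $\tau^*L$. On the generic fibre of $q$ the map $\tau$ is a translation, so $L'\otimes L^{-1}$ is numerically trivial there. In a flat projective family with geometrically integral fibres, numerical triviality is an open and closed condition \cite[Theorems~9.6.3 and~9.6.16]{Kle05}. Therefore $L'$ is numerically equivalent to $L$ on every fibre, and so it is $q$-ample. Since $\tau$ identifies the graded algebras $\bigoplus q_*L^{m}$ and $\bigoplus q_*L'^{m}$, it extends to an automorphism of $N$.

Composing with the second projection we obtain a morphism $P\times_BM\to M$. It maps $P\times_BP$ to $P$, because $\tau$ preserves the smooth locus of $q$. The second component of $\tau^{-1}(x,e)$ provides the inverse of $x$. The axioms of a commutative group and of an action hold on the generic fibre, hence everywhere by flatness and separatedness.
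\end{proof}

If $P$ is a group of translations and $b\in B$, then by Chevalley's theorem the geometric fibre of $P$ over $b$ is an extension of an abelian variety by a product $T\times U$, where $T$ is a torus and $U$ is smooth, connected and unipotent. We put
\[ \de(b):=\dim T+\dim U. \]
Thus $n-\de(b)$ is the dimension of the Albanese variety of this fibre.

Suppose that $M_b$ is geometrically integral of dimension $n$. As $M$ and $B$ are regular, $f$ is flat along $M_b$. So it is flat with geometrically integral fibres over a neighbourhood of $b$ \cite[IV.12.2.4]{EGA}. After an \'etale base change, which does not affect $c(b)$, its smooth locus has a section and Proposition~\ref{law} applies. This gives the number $\de(b)$ of the introduction.

From now on we fix a group of translations $P$, with neutral section $e$ and Lie algebra $\fg$. A local section $\xi$ of $\fg$ defines a vertical vector field $\xi_M$ on $M$. As in characteristic zero, these vector fields are Hamiltonian.

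\begin{lem}\label{ham}
There is an isomorphism $\alpha:\fg\to\Omega_{B/S}$ such that $\omega(\xi_M,-)=f^*\alpha(\xi)$ for every local section $\xi$ of $\fg$.
\end{lem}

\begin{proof}
Put $\alpha(\xi):=e^*\omega(\xi_M,-)$. On the generic fibre $A$ the form $\omega(\xi_M,-)$ annihilates the vertical vectors, because $\omega$ vanishes on $A$. It is therefore a section of the trivial bundle $f^*\Omega_{B/S}|_A$. As $A$ is proper, this section is constant, and so equal to $f^*\alpha(\xi)$. The equality extends to $M$ because $\Omega_{M/S}$ is locally free.

If $\xi(b)\neq0$, then $\xi_M$ does not vanish at $e(b)$, as $P$ is open in $M$. Since $\omega$ is non-degenerate we get $\alpha(\xi)(b)\neq0$. Hence $\alpha$ is a fibrewise injective map of vector bundles of rank $n$.
\end{proof}

\begin{lem}\label{diff}
Let $k\subset K\subset K'$ be fields, with $K'|K$ purely inseparable of degree $p^r$. Then the kernel of $\Omega_{K/k}\otimes K'\to\Omega_{K'/k}$ has dimension at most $r$.
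\end{lem}

\begin{proof}
By induction we may assume that $K'=K[X]/(X^p-a)$. Then the kernel is spanned by $da$.
\end{proof}

\begin{prop}\label{lower}
Let $b\in B$, let $K|\kappa(b)$ be a separable extension, and let $K'|K$ be purely inseparable of degree $p^r$. Let $z\in M_b(K')$, and let $\fh\subset\fg\otimes K'$ be a subspace whose vector fields vanish at $z$. Then
\[ \dim\fh\leq c(b)+r. \]
\end{prop}

\begin{proof}
Let $k$ be the residue field of the point of $S$ below $b$. The natural map
\begin{equation}\label{nat}
\Omega_{B/S}\otimes K'\longrightarrow\Omega_{K'/k}
\end{equation}
factors through $z^*\Omega_{M/S}$. By Lemma~\ref{ham}, its kernel therefore contains $\alpha(\fh)$. On the other hand, \eqref{nat} is the composite
\[
\Omega_{B/S}\otimes K'\to\Omega_{\kappa(b)/k}\otimes K'\to\Omega_{K/k}\otimes K'\to\Omega_{K'/k}.
\]
The first map is onto a space of dimension at least $\trdeg(\kappa(b)|k)=n-c(b)$, so its kernel has dimension at most $c(b)$. The second is injective because $K|\kappa(b)$ is separable. The kernel of the third has dimension at most $r$ by Lemma~\ref{diff}.
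\end{proof}

\section{Wild monodromy and generic smoothness}\label{monodromy}

We keep the group of translations $P$, and fix a point $b\in B$ of odd residue characteristic $p$ that is not the generic point of $B$. We abbreviate $\de=\de(b)$. Over an algebraically closed field, Borel's theorem gives a point of $M_b$ fixed by $T\times U$. In order to apply Proposition~\ref{lower} we need control over the field of definition.

Blow up the closed point of the regular local ring $\OO_{B,b}$, and let $R$ be the strict henselization of the local ring at the generic point of the exceptional divisor. This is a discrete valuation ring dominating $\OO_{B,b}$. Its residue field $K$ is the separable closure of a purely transcendental extension of $\kappa(b)$, and so $K|\kappa(b)$ is separable. Let $\cK$ be the fraction field of $R$.

By Dirichlet's theorem there is an odd prime $\ell$ that generates $(\Z/p^2\Z)^*$. Let
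\[ \cK':=\cK(A[\ell]), \]
let $R'$ be the integral closure of $R$ in $\cK'$, and let $K'$ be its residue field. As $K$ is separably closed, $K'|K$ is purely inseparable, say of degree $p^r$. The following estimate is Minkowski's argument (see \cite{Ser07}), as it is applied to inertia groups in \cite{ST68} and \cite{SZ98}.

\begin{lem}\label{mink}
We have $r\leq\mu_p(2\de)$.
\end{lem}

\begin{proof}
The Galois group $\Gamma$ of $\cK'|\cK$ acts faithfully on $A[\ell]\cong\F_\ell^{2n}$. The group $P(K)[\ell]$ has dimension $2(n-\de)+\dim T$ over $\F_\ell$. As $P_R[\ell]$ is \'etale and separated over the henselian ring $R$, this group lifts to a subgroup of $A(\cK)[\ell]$. Hence $\Gamma$ fixes pointwise a subspace of $A[\ell]$ of codimension $2\de$. The elements of $\Gamma$ that also act trivially on the quotient form an $\ell$-group. So a Sylow $p$-subgroup of $\Gamma$ embeds in $\GL_{2\de}(\F_\ell)$.

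By the choice of $\ell$, the $p$-adic valuation of $\ell^i-1$ is $1+v_p(i)$ if $p-1$ divides $i$, and zero otherwise. Summing over $1\leq i\leq2\de$, we find that the order of $\GL_{2\de}(\F_\ell)$ has valuation $\mu_p(2\de)$. Finally, the residue degree $p^r$ divides $[\cK':\cK]=|\Gamma|$.
\end{proof}

\begin{prop}\label{fixed}
There are a point $z\in M_b(K')$ and a subspace $\fh\subset\fg\otimes K'$ of dimension at least $\de$ whose vector fields vanish at $z$.
\end{prop}

\begin{proof}
Let $\cA$ be the identity component of the N\'eron model of $A_{\cK'}$ over $R'$. We use Raynaud's criterion \cite[IX.4.7]{SGA7}: an abelian variety whose $\ell$-torsion is unramified, for an integer $\ell\geq3$ prime to the residue characteristic, has semistable reduction. Thus the special fibre $\cA_{K'}$ is a semi-abelian variety.

By the N\'eron mapping property, the identity of $A_{\cK'}$ extends to a homomorphism $\rho:P_{R'}\to\cA$. Put
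\[ \fn:=\ker\big(d\rho:\fg\otimes K'\to\Lie\cA_{K'}\big). \]
Every homomorphism from $U$ to a semi-abelian variety is trivial, and so
\begin{equation}\label{unip}
\Lie U\subset\fn\otimes_{K'}\ov K.
\end{equation}

Since $\cA$ is regular and $M_{R'}$ is proper over $R'$, the identity of $A_{\cK'}$ also extends to a morphism
\[ \psi:W\longrightarrow M_{R'}, \]
where $W\subset\cA$ is an open subscheme that meets the special fibre. Let $\xi\in\fg\otimes R'$, and view $d\rho(\xi)$ as an invariant vector field on $\cA$. Then
\begin{equation}\label{related}
d\psi\big(d\rho(\xi)\big)=\psi^*\xi_M .
\end{equation}
Indeed, both sides are homomorphisms $\psi^*\Omega_{M_{R'}/R'}\to\OO_W$, they agree on the generic fibre, and $W$ is flat over $R'$.

The field $K'$ is separably closed and $W_{K'}$ is smooth and non-empty, so there is a point $w\in W(K')$. By \eqref{related}, the vector fields of $\fn$ vanish at $z_0:=\psi(w)$. In other words, their zero scheme $Z\subset M_b\otimes K'$ has a rational point. The scheme $Z$ is proper, and it is stable under $P_{K'}$ because $P$ is commutative.

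It remains to take the torus into account. It is the closure of its points of $\ell$-power order, and these are rational over the separably closed field $K$. Hence $T$ is defined and split over $K$, say $T=\Gm^t$. For $i=1,\dots,t$ let $z_i\in Z(K')$ be the limit at $0$ of the orbit of $z_{i-1}$ under the $i$-th factor. Then $z_i$ is fixed by the first $i$ factors, and so $z:=z_t$ is fixed by $T$. Therefore the vector fields of $\fh:=\fn+\Lie T_{K'}$ vanish at $z$. By \eqref{unip} we have $\dim\fh\geq\dim U+\dim T=\de$.
\end{proof}

We obtain the following statement, in which the fibres of $f$ are allowed to be reducible.

\begin{thm}\label{general}
Let $f:M\to B$ be a Lagrangian fibration over $S$ that admits a group of translations. Then every point $b\in B$ of residue characteristic $p>0$ satisfies
\[ \de(b)\leq c(b)+\mu_p\big(2\de(b)\big). \]
\end{thm}

\begin{proof}
If $b$ is the generic point of $B$ then $\de(b)=0$, and if $p=2$ then $\mu_p(2\de)\geq\de$. In the remaining cases we combine Propositions~\ref{lower} and~\ref{fixed} with Lemma~\ref{mink}.
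\end{proof}

Together with Proposition~\ref{law} this proves Theorem~\ref{delta}~(a); note that $\mu_p(2\de)=0$ if $p>2n+1$. Summing the geometric series we get $\mu_p(2\de)\leq 2p\de/(p-1)^2$, and the factor $2p/(p-1)^2$ is smaller than $1$ exactly when $p\geq5$. Hence:

\begin{cor}\label{linear}
In the situation of Theorem~\ref{delta} or Theorem~\ref{general}, if $p\geq5$ then
\[ c(b)\geq\frac{p^2-4p+1}{(p-1)^2}\,\de(b)\geq\frac38\,\de(b). \]
In particular $\de(b)=0$ if $c(b)=0$, and $\de(b)\leq1$ if $c(b)=1$ and $p\geq7$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{main}~(a)]
Let $b$ be a generic point of $B_k$, so that $c(b)=0$. As $\OO_{B,b}$ is a discrete valuation ring, $f$ is flat over $b$ and $M_b$ has dimension $n$. The fibre $M_b$ is regular, being a localization of $M_k$, and it is geometrically connected. Regularity is preserved by separable extensions, so $M_b$ is geometrically irreducible. It is geometrically reduced by hypothesis.

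By Corollary~\ref{linear} we have $\de(b)=0$. Thus the smooth locus of the geometric fibre over $b$ is an abelian variety. Being open and proper, it is the whole fibre. The assertion on the general fibre follows by spreading out.
\end{proof}

For projective hyperk\"ahler varieties it suffices to lift a line bundle with its sections.

\begin{cor}\label{hk}
Let $M$ be a smooth projective scheme over a discrete valuation ring of characteristic zero with residue field $k$ of characteristic $p\geq5$. Assume that $M$ carries a nowhere degenerate relative $2$-form, and that its geometric generic fibre is an irreducible symplectic variety of dimension $2n$. Let $\varphi:M_k\to\PP^n_k$ be a separable morphism with $\varphi_*\OO=\OO$. If $\varphi^*\OO(1)$ extends to a line bundle $L$ on $M$ with at least $n+1$ independent sections on the generic fibre, then the general fibre of $\varphi$ is geometrically an abelian variety.
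\end{cor}

\begin{proof}
The reduction of the free module $H^0(M,L)$ injects into $H^0(M_k,L)\cong k^{n+1}$, and so the two are equal. Hence $\varphi$ lifts to a surjective morphism $f:M\to\PP^n$. It is flat over the generic point of $\PP^n_k$, so by semicontinuity of $h^0(\OO)$ its generic fibre is geometrically connected. By Matsushita's theorem \cite{Mat99}, the general fibre of such a fibration of an irreducible symplectic variety in characteristic zero is a Lagrangian abelian variety. Now Theorem~\ref{main} applies.
\end{proof}

\section{Genus drop and the degree of constant field extensions}\label{curves}

Let $F|K$ be a one-dimensional separable function field of genus $g$ and geometric genus $\ov g$. Its Frobenius pullback is
\[ F_1|K,\qquad F_1:=F^pK=F^p\otimes_{K^p}K. \]
The Frobenius map identifies $FK^{1/p}|K^{1/p}$ with $F_1|K$. A curve that stays regular over $K^{1/p}$ is smooth, so the genus $g_1$ of $F_1|K$ is smaller than $g$ unless $g=\ov g$. We show that the drop from $g$ to $g_1$ already takes place over a small subfield of $K^{1/p}$.

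Formula~\eqref{drop} below is a known form of Tate's theorem (compare \cite{Eke87}, \cite{Sc09}, \cite{PW22}), and derivations of the constant field are used in a similar way in \cite{JW21}. What we add is the descent to a subfield.

\begin{prop}\label{step}
Assume that $[K:K^p]=p^m$ is finite. Then there is a field $K\subset K'\subset K^{1/p}$ with $[K':K]\leq p^{\,2(g-g_1)/(p-1)}$ such that $FK'|K'$ has genus $g_1$.
\end{prop}

\begin{proof}
Let $C_1$ and $C^p$ be the regular proper curves of $F_1|K$ and $F^p|K^p$. The second has genus $g$, and there is a finite flat morphism $\pi:C_1\to C^p$ of degree $p^m$. Let $\OO\subset\OO_1$ be the local rings at corresponding closed points. As $\OO_1^p\subset\OO$, the ramification index is $1$ or $p$. Lifting a $p$-basis of the residue extension, and adding a local parameter in the ramified case, we obtain
\[ \OO_1=\OO[x_1,\dots,x_m]/(x_1^p-a_1,\dots,x_m^p-a_m). \]
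So $\Omega:=\Omega_{C_1/C^p}$ is locally free of rank $m$. The top cohomology sheaf $H$ of the relative de Rham complex is a line bundle on $C^p$, generated by $(x_1\cdots x_m)^{p-1}dx_1\wedge\dots\wedge dx_m$, and the inverse Cartier operator gives $\pi^*H\cong(\det\Omega)^p$. The pairing $\pi_*\OO_{C_1}\times\pi_*\det\Omega\to H$ is perfect. Hence the dualizing sheaf of $\pi$ is $(\det\Omega)^{1-p}$, and taking degrees over $K$ we get
\begin{equation}\label{drop}
2(g-g_1)=(p-1)\deg\Omega.
\end{equation}

Let $D:=\Der(K|K^p)$, acting $F^p$-linearly on $F_1$. The map $\Omega_{K/K^p}\otimes\OO_{C_1}\to\Omega$ is generically an isomorphism. Dualizing it we obtain an exact sequence
\[ 0\to\Omega^\vee\to D\otimes_K\OO_{C_1}\to Q\to0, \]
where $Q$ is a torsion sheaf with $\dim_KH^0(Q)=\deg\Omega$. The kernel $D_0$ of $D\to H^0(Q)$ consists of the derivations that preserve every local ring of $C_1$. It is a $K$-subspace closed under brackets and $p$-th powers. By Jacobson's correspondence \cite[IV.8]{Jac64} we have $D_0=\Der(K|K_0)$ for a field $K^p\subset K_0\subset K$, and
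\[ [K_0:K^p]=p^{\dim D/D_0}\leq p^{\deg\Omega}. \]

Put $F_0:=F^pK_0$, so that $F_1=F_0\otimes_{K_0}K$. The algebra $\End_{K_0}(K)$ is generated by $K$ and $D_0$, and therefore preserves every local ring $\OO_1$ of $C_1$. As it is a full matrix algebra over $K_0$, it follows that
\[ \OO_1=(\OO_1\cap F_0)\otimes_{K_0}K. \]
Thus $C_1$ is the base change of the regular proper curve of $F_0|K_0$, and so $F_0|K_0$ has genus $g_1$. Taking $p$-th roots and using \eqref{drop}, we see that $K':=K_0^{1/p}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ff}]
(a) The regular proper curve of $F|K$ descends to a finitely generated subfield of $K$, over which it is still regular. A smooth model over an extension of this subfield stays smooth over the compositum with $K$. So we may assume that $K$ is finitely generated, and then the bound follows from Proposition~\ref{step} by induction on $g-\ov g$.

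For sharpness let $p$ and $m$ be odd, let $K=\F_p(t_0,\dots,t_{m-1})$, and consider
\[ y^2=\phi(x):=x^{pm}+t_{m-1}x^{p(m-1)}+\dots+t_1x^p+t_0. \]
We have $\phi=h^p$, where $h$ is separable of degree $m$ and irreducible over the perfect closure of $K$. Thus $g=(pm-1)/2$ and $\ov g=(m-1)/2$. Over a purely inseparable extension $K'$ the polynomial $\phi$ remains irreducible, and the genus remains $g$, unless $h\in K'[x]$. This requires $[K':K]\geq p^m$, and $m=2(g-\ov g)/(p-1)$.

\medskip

(b) Let $k$ be the ground field, let $K=k(V)$, and let $C_K\subset Y_K$ be the generic member. Its function field has genus at most $p_a(C)$. By (a) there is a purely inseparable extension $K'|K$ of degree $p^r$, with $r\leq2\de/(p-1)$, over which the normalization of $C_K$ becomes smooth. We denote this curve over $K'$ again by $\wt C$. By Lemma~\ref{diff} the restriction map
\begin{equation}\label{restr}
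\Der_k(K',K')\longrightarrow\Der_k(K,K')
\end{equation}
has rank at least $\dim V-r$.

As $\wt C$ is smooth, a derivation $\pa\in\Der_k(K',K')$ extends locally to a derivation $\wt\pa$ of $\OO_{\wt C}$, uniquely up to $T_{\wt C/K'}$. Therefore the rule $v\mapsto d\nu(\wt\pa)\wedge d\nu(v)$ defines a global section
\[ \sigma(\pa)\in\Hom\big(T_{\wt C/K'},\nu^*\omega_Y^{-1}\big)=H^0\big(\wt C,\omega_{\wt C}\otimes\nu^*\omega_Y^{-1}\big), \]
which depends $K'$-linearly on $\pa$. It suffices to show that the kernel of $\sigma$ is contained in the kernel of \eqref{restr}.

Suppose that $\sigma(\pa)=0$. Since $\wt C\to Y_{K'}$ is generically an immersion, at the generic point of $\wt C$ we can choose $\wt\pa$ so that it annihilates the functions coming from $Y$. Let $\phi\in\OO_Y\otimes_kK$ be a local equation of $C_K$. Applying $\wt\pa$ to the relation $\phi=0$, we find that $(1\otimes\pa)\phi$ vanishes on $C_{K'}$. This means that the tangent vector $\pa|_K$ of $V$ has image zero in the space of sections of the normal bundle of $C_{K'}$, which is the tangent space of the Hilbert scheme. As $V$ is a subvariety of the Hilbert scheme, we conclude that $\pa|_K=0$.
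\end{proof}

The inequality in (b) is an equality for the fibres of the pencil $y^2=x^p+t$, with $p$ odd, on a smooth surface on which the pencil has no base points. There $\dim V=1$ and $\de=(p-1)/2$, while $\omega_{\wt C}\otimes\nu^*\omega_Y^{-1}$ has degree $1-p$.

\section{Lagrangian fibrations with many singular fibres}\label{examples}

We begin with Theorem~\ref{main}~(b). Let $p=2$ or $p=3$, and let $M\subset\PP^2\times\AAA^1$ be the scheme over $\Z_{(p)}$ given by
\[ y^2z=x^3+tz^3. \]
It is smooth, and by adjunction it carries a nowhere vanishing $2$-form. So $M\to\AAA^1$ is a Lagrangian fibration with $n=1$. Modulo $p$ all its fibres are cuspidal cubics. The $n$-fold product gives an example in each dimension.

Next we show that separability is needed in Theorem~\ref{main}, for every $p$. Take an elliptic curve $E$ over a discrete valuation ring of mixed characteristic $(0,p)$. After a finite extension, $E$ has a line bundle $\Lambda$ of order $p$ whose reduction is trivial. Let $M$ be the total space of $\Lambda$ with the zero section removed; its canonical bundle is trivial. The $p$-th power map and a trivialization of $\Lambda^p$ define a projective morphism $f:M\to\Gm$. The geometric generic fibre is a connected \'etale cover of $E$, so $f$ is a Lagrangian fibration. Its reduction is the map $E_k\times\Gm\to\Gm$, $(x,u)\mapsto u^p$, up to a constant factor.

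Finally we prove Theorem~\ref{delta}~(b). Let $k=\ov\F_p$ with $p\geq5$, and assume first that $n=(p-1)/2$. For $h\in\AAA^n$ consider the curve
\[ C_h:\quad y^2=x^p+h_1x^{n-1}+\dots+h_{n-1}x+h_n, \]
completed by one smooth point at infinity. It is integral of arithmetic genus $n$, and it is smooth for general $h$ because $n\geq2$.

These curves lie on a symplectic surface. Put $w:=z^{p+3}v$, and let $Y$ be the smooth separated surface obtained by gluing the $(x,y)$-plane to the open set $\{w\neq1\}$ of the $(z,v)$-plane, where $\{xy\neq0\}$ is identified with $\{z\neq0\}$ by
\[ x=\frac{1-w}{z^2},\qquad y=\frac{(1-w)^n}{z^p}. \]
Then $dx\wedge dy=(1-w)^n\,dv\wedge dz$ vanishes nowhere on $Y$. In the second chart the curve $C_h$ has the equation
\[ v=\sum_{i=1}^n h_i\,z^{2i-2}(1-w)^{-n-i}, \]
so its point at infinity is $(z,v)=(0,h_1)$, and $C_h$ is a complete curve in $Y$.

Let $f:M\to\AAA^n$ be the relative compactified Jacobian. As the curves lie on a smooth surface, $f$ is flat and projective with geometrically integral fibres of dimension $n$ \cite{AIK77}. We apply the construction of Mukai \cite{Muk84} and Beauville \cite{Bea91}. A point of $M$ is a simple sheaf $\cF$ on $Y$ with proper support. The tangent space of $M$ at this point injects into $\Ext^1_Y(\cF,\cF)$, because a deformation of $\cF$ determines the deformation of its Fitting support $C_h$. By Serre duality and Riemann--Roch, this Ext group has dimension $2+C_h^2=2n$. Hence $M$ is smooth with tangent spaces $\Ext^1_Y(\cF,\cF)$, and Serre duality provides a non-degenerate $2$-form. The Jacobians of the smooth curves $C_h$ are Lagrangian, since on their tangent spaces $H^1(\OO_{C_h})$ the pairing factors through $H^2(\OO_{C_h})=0$. Thus $f$ is a Lagrangian fibration over $k$.

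Let $b$ be the generic point of the line $h_1=\dots=h_{n-1}=0$. Geometrically the corresponding curve is $y^2=(x+h_n^{1/p})^p$, which is rational and unibranch, and so its Jacobian is unipotent. Therefore
\[ \de(b)=n,\qquad c(b)=n-1,\qquad \mu_p\big(2\de(b)\big)=1. \]
Multiplying $f$ by copies of $E\times\AAA^1\to\AAA^1$, where $E$ is an elliptic curve over $k$, we get a point with $\de>c$ in every dimension $n\geq(p-1)/2$. This proves Theorem~\ref{delta}~(b).

The product of $m$ copies of $f$, for $1\leq m\leq p-1$, has a point with $\de=m(p-1)/2$ and $\de-c=m=\mu_p(2\de)$. So equality holds in Theorem~\ref{delta}~(a) for all these values of $\de$.

\begin{thebibliography}{HiSt25}

\bibitem[AIK77]{AIK77} A. Altman, A. Iarrobino and S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1--12.

\bibitem[AF16]{AF16} D. Arinkin and R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. \textbf{165} (2016), 2991--3042.

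\bibitem[Bea91]{Bea91} A. Beauville, \emph{Syst\`emes hamiltoniens compl\`etement int\'egrables associ\'es aux surfaces K3}, Problems in the theory of surfaces and their classification (Cortona, 1988), Academic Press, 1991, 25--31.

\bibitem[BM76]{BM76} E. Bombieri and D. Mumford, \emph{Enriques' classification of surfaces in char.~$p$. III}, Invent. Math. \textbf{35} (1976), 197--232.

\bibitem[CKS26]{CKS26} M. A. de Cataldo, Y.-J. Kim and C. Schnell, \emph{Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES, 1960--1967.

\bibitem[Eke87]{Eke87} T. Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2, 1987, 139--149.

\bibitem[HiSt25]{HiSt25} C. Hilario and K.-O. St\"ohr, \emph{A class of geometrically elliptic fibrations by plane projective quartic curves}, arXiv preprint, October 2025.

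\bibitem[IIL20]{IIL20} K. Ito, T. Ito and C. Liedtke, \emph{Deformations of rational curves in positive characteristic}, J. Reine Angew. Math. \textbf{769} (2020), 55--86.

\bibitem[Jac64]{Jac64} N. Jacobson, \emph{Lectures in abstract algebra III}, Van Nostrand, 1964.

\bibitem[JW21]{JW21} L. Ji and J. Waldron, \emph{Structure of geometrically non-reduced varieties}, Trans. Amer. Math. Soc. \textbf{374} (2021), 8333--8363.

\bibitem[Kim24]{Kim24} Y.-J. Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.

\bibitem[Kle05]{Kle05} S. Kleiman, \emph{The Picard scheme}, Fundamental algebraic geometry, Math. Surveys Monogr. \textbf{123}, Amer. Math. Soc., 2005, 235--321.

\bibitem[Kol25]{Kol25} J. Koll\'ar, \emph{N\'eron models, minimal models, and birational group actions}, arXiv:2502.13800.

\bibitem[Mat99]{Mat99} D. Matsushita, \emph{On fibre space structures of a projective irreducible symplectic manifold}, Topology \textbf{38} (1999), 79--83; Addendum, Topology \textbf{40} (2001), 431--432.

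\bibitem[Muk84]{Muk84} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984), 101--116.

\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Ng\^o11]{Ngo11} B. C. Ng\^o, \emph{Decomposition theorem and abelian fibration}, On the stabilization of the trace formula, International Press, 2011, 253--264.

\bibitem[PW22]{PW22} Z. Patakfalvi and J. Waldron, \emph{Singularities of general fibers and the LMMP}, Amer. J. Math. \textbf{144} (2022), 505--540.

\bibitem[Sc09]{Sc09} S. Schr\"oer, \emph{On genus change in algebraic curves over imperfect fields}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1239--1243.

\bibitem[Ser07]{Ser07} J.-P. Serre, \emph{Bounds for the orders of the finite subgroups of $G(k)$}, Group representation theory, EPFL Press, 2007, 405--450.

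\bibitem[ST68]{ST68} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968), 492--517.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[SZ98]{SZ98} A. Silverberg and Yu. G. Zarhin, \emph{Subgroups of inertia groups arising from abelian varieties}, J. Algebra \textbf{209} (1998), 94--107.

\bibitem[Tate52]{Tate52} J. Tate, \emph{Genus change in inseparable extensions of function fields}, Proc. Amer. Math. Soc. \textbf{3} (1952), 400--406.

\bibitem[Tyo13]{Tyo13} I. Tyomkin, \emph{On Zariski's theorem in positive characteristic}, J. Eur. Math. Soc. \textbf{15} (2013), 1783--1803.

\bibitem[WZ26]{WZ26} C. Wang and L. Zhang, \emph{Geometric singularities of regular surfaces with nef anti-canonical divisors over imperfect fields}, arXiv:2604.05293.

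\bibitem[Zou26]{Zou26} H. Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
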